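\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\newcommand{\qed}{\hfill$\square$}
\newcommand{\RR}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Tm}{T_{\max}}

\begin{document}

\title{Finite time collapse of viscous white dwarfs\\ above the Chandrasekhar mass}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Radially symmetric solutions to the Navier-Stokes-Poisson system in a ball, with the white dwarf equation of state and a viscosity proportional to the density, are shown to be global if and only if their mass does not exceed the Chandrasekhar mass. Above this value every solution collapses in finite time, and at least one Chandrasekhar mass concentrates at the centre. In the whole space, the lifespan of weak solutions with low energy is bounded explicitly. The proof rests on two inequalities of virial type, in which the effect of inertia is absorbed by the dissipation of the energy.
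\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{sec1}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We investigate whether a self-gravitating fluid which is heavier than Chandrasekhar's limit has to collapse in finite time. The density $\rho$ and the velocity $\bu$ of the fluid obey the Navier-Stokes-Poisson system
\begin{align}
\partial_t\rho+\dv(\rho\bu)&=0 &&\text{in } (0,\infty)\times B\,,\label{a1}\\
\partial_t(\rho\bu)+\dv(\rho\bu\otimes\bu)+\nabla p(\rho)&=\nu\dv(\rho\,\mathbb D\bu)-\rho\nabla\Phi &&\text{in } (0,\infty)\times B\,,\label{a2}\\
\bu&=0 &&\text{on } (0,\infty)\times\partial B\,,\label{a3}\\
(\rho,\bu)(0)&=(\rho_0,\bu_0) &&\text{in } B\,.\label{a4}
\end{align}
Here $B$ is the ball of $\RR^3$ with centre $0$ and radius $R$, $\nu>0$ is the kinematic viscosity, $\mathbb D\bu$ is the symmetric part of $\nabla\bu$, and $\Phi(t,x):=-\int_B\rho(t,y)|x-y|^{-1}dy$ is the gravitational potential. The pressure in a white dwarf is given by
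\begin{equation}\label{a5}
p(0)=0\,,\qquad p'(\rho)=\frac{4K}{3}\,\frac{\rho^{2/3}}{\sqrt{a+\rho^{2/3}}}\,,
\end{equation}
with $K>0$ and $a>0$, and the choice $a=0$ gives the polytrope $p=K\rho^{4/3}$. The mass $M:=\int_B\rho\,dx$ is conserved, and the energy
\begin{equation}\label{a6}
E:=\int_B\Big(\frac12\rho|\bu|^2+H(\rho)+\frac12\rho\,\Phi\Big)dx\,,\qquad H(\rho):=\rho\int_0^\rho\frac{p(s)}{s^2}\,ds\,,
\end{equation}
is a Liapunov functional.

At high densities the pressure \eqref{a5} and gravity scale in the same way, and their balance is decided by the Chandrasekhar mass
\begin{equation}\label{a7}
M_c:=4\pi\Big(\frac K\pi\Big)^{3/2}\xi_1^2\,|\vartheta'(\xi_1)|\,.
\end{equation}
In this formula $\vartheta$ solves the Lane-Emden equation $\vartheta''+2\vartheta'/\xi+\vartheta^3=0$ with $\vartheta(0)=1$, $\vartheta'(0)=0$, and $\xi_1$ is its first zero. The static theory is complete \cite{Ch39,LY87}: the energy is bounded from below if and only if $M\le M_c$, and no star with $M>M_c$ is in equilibrium. The classical prediction drawn from this is that heavier stars collapse.

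The rigorous dynamical results mostly concern the other side of the threshold. Collapse to a point is excluded for small masses in \cite{DLYY02}, global radial weak solutions to \eqref{a1}-\eqref{a2} are constructed under a mass restriction in \cite{DL15}, and global radial solutions to the inviscid white dwarf model with $M<M_c$ are obtained in \cite{CHLWW24} as limits of solutions to \eqref{a1}-\eqref{a2}. Collapse is known for particular inviscid polytropic flows. These include the homologous solutions for $p=K\rho^{4/3}$ \cite{GW80,Ma92} and, for $p=K\rho^\gamma$ with $\gamma<4/3$, the nearly pressureless solutions of \cite{GHJ21a} and the self-similar solutions of \cite{GHJ21b,GHJS22}. The general non-existence theorems \cite{MP90,Xi98} detect a loss of smoothness in the presence of vacuum and do not show that matter concentrates. For viscous polytropes with $6/5<\gamma<4/3$ the equilibria are unstable \cite{JT13}, but this does not determine the fate of the star. We know of no three-dimensional fluid model with inertia for which the condition $M>M_c$ has been proved to force collapse.

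Much more is available in the absence of inertia. The overdamped model with $p=K\rho^{4/3}$ is a Keller-Segel system with degenerate diffusion, for which negative energy leads to blow-up \cite{BCL09}, and so does any supercritical mass in the radial case \cite{BK13}. The virial identity explains the difference. For an inviscid fluid in $\RR^3$ with this pressure, it reads
$$
\frac{d}{dt}\int_{\RR^3}\rho\,\bu\cdot x\,dx=E+\frac12\int_{\RR^3}\rho|\bu|^2\,dx\,,
$$
and the last term, which is absent from the overdamped model, has the wrong sign.

Cie\'slak and Lauren\c cot \cite{CL10} met a similar obstruction in a one-dimensional chemotaxis system, where the finite relaxation time of the chemical adds an unsigned term to the virial identity. They built their virial functional from the cumulative distribution function, absorbed the extra term in the dissipation of the Liapunov functional, and concluded with a lower bound for the latter. The purpose of this paper is to carry this idea over to \eqref{a1}-\eqref{a4}, with inertia in the role of the relaxation. We assume that
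\begin{equation}\label{a8}
p\in\mathcal C^1([0,\infty))\cap\mathcal C^2((0,\infty))\,,\quad p(0)=0\,,\quad p'>0\text{ in }(0,\infty)\,,\quad\int_0^1\frac{p(s)}{s^2}\,ds<\infty\,,
\end{equation}
and that there are $K>0$ and $\kappa\ge0$ such that
\begin{equation}\label{a9}
\frac{4K}{3}\rho^{1/3}-\kappa\rho^{-1/3}\le p'(\rho)\le\frac{4K}{3}\rho^{1/3}\,,\qquad\rho>0\,.
\end{equation}
Both conditions hold for \eqref{a5} with any $a\ge0$. A vector field is called radial if it has the form $u(|x|)\,x/|x|$, and the initial data satisfy
\begin{equation}\label{a10}
0<\rho_0\in\mathcal C^1(\bar B)\,,\quad\bu_0\in\mathcal C^2(\bar B;\RR^3)\,,\quad\bu_0=0\text{ on }\partial B\,,\quad\rho_0\text{ and }\bu_0\text{ are radial}\,.
\end{equation}

\begin{thm}\label{th1}
Let $R>0$ and $\nu>0$, assume \eqref{a8}, \eqref{a9}, and \eqref{a10}, and set $M:=\int_B\rho_0\,dx$. Then \eqref{a1}-\eqref{a4} has a unique maximal radial solution
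\begin{equation}\label{a11}
0<\rho\in\mathcal C^1([0,\Tm)\times\bar B)\,,\qquad\bu\in W^{2,1}_6((0,T)\times B)\ \text{ for all } T<\Tm\,,
\end{equation}
and the following alternative holds.
\begin{itemize}
\item[(i)] If $M\le M_c$, then $\Tm=\infty$.
\item[(ii)] If $M>M_c$, then $\Tm<\infty$ and $E(t)\to-\infty$ as $t\to\Tm$. Moreover, for every $r_0\in(0,R)$,
\begin{equation}\label{a12}
\int_{\{|x|<r_0\}}\rho(t,x)\,dx>M_c\quad\text{ for all $t$ sufficiently close to }\Tm\,.
\end{equation}
\end{itemize}
\end{thm}

The main assertion is (ii). It requires no concentration of $\rho_0$, no sign of the energy, and no restriction on $\bu_0$, $R$, or $\nu$. By \eqref{a12} the singularity is a true gravitational collapse, and $\|\rho(t)\|_s\to\infty$ for every $s>1$. We also prove a result which needs neither the container nor smoothness (Theorem~\ref{th6}). It implies that, for $p=K\rho^\gamma$ with $1<\gamma\le4/3$, no radial weak solution in $\RR^3$ with negative energy is global.

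\begin{rem}\label{re2}
Radial symmetry and the proportionality of the viscosity to the density are essential in our proof. The latter is the viscosity law of \cite{DL15,CHLWW24}. We do not settle the corresponding questions for a constant viscosity or for $\nu=0$, and our bounds on $\Tm$ degenerate as $\nu\to0$.
\end{rem}

Section~\ref{sec2} deals with well-posedness and shows that a solution is global as long as its energy is bounded from below, which gives (i). Unlike in \cite{CL10}, the Liapunov functional has no lower bound when $M>M_c$. In Section~\ref{sec3} we first use a localized virial identity to show that it does have one along every global solution. We then construct, from the cumulative mass, a non-negative functional $\mathcal V$ such that $\mathcal V+\Lambda E$ decreases at a fixed rate for a suitable constant $\Lambda$ when $M>M_c$. These two facts are incompatible with global existence.

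%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Well-posedness and energy}\label{sec2}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We write $r=|x|$ and $\bu=u\,x/r$, so that $\mathbb D\bu=\nabla\bu$ and $|\nabla\bu|^2=(\partial_ru)^2+2u^2/r^2$. We introduce the cumulative mass, the gravity, and the dissipation
$$
m(t,r):=\int_{\{|x|<r\}}\rho(t,x)\,dx\,,\qquad g:=\frac m{r^2}\,,\qquad D:=\nu\int_B\rho\,|\nabla\bu|^2\,dx\,.
$$
By Newton's theorem, $\nabla\Phi=g\,x/r$ and $W:=-\frac12\int_B\rho\Phi\,dx=\int_B(\rho m/r)\,dx$. Radial symmetry also gives
\begin{equation}\label{b1}
\int_B\rho\,\frac{u^2}{r^2}\,dx\le\frac{D}{2\nu}\,,\qquad\int_B\rho\,\frac{|u|}{r}\,dx\le\Big(\frac{MD}{2\nu}\Big)^{1/2}\,.
\end{equation}
A dot denotes the derivative along particle paths, $\dot F=\partial_tF+u\,\partial_rF$. Thus
\begin{equation}\label{b2}
\dot m=0\,,\quad\dot r=u\,,\quad\dot\rho=-\rho\Big(\partial_ru+\frac{2u}r\Big)\,,\quad\frac d{dt}\int_B\rho F\,dx=\int_B\rho\dot F\,dx\,.
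\end{equation}
Finally, we use the effective velocity of Bresch and Desjardins \cite{BD03},
$$
w:=u+\nu\,\partial_r\log\rho\,,\qquad\text{and set}\qquad k:=\frac{p'(\rho)}{\nu}\,.
$$

\begin{prop}\label{pr3}
Assume \eqref{a8} and \eqref{a10}. There is a unique maximal radial solution to \eqref{a1}-\eqref{a4} in the class \eqref{a11}. Its mass is constant, $\nabla\bu$ is continuous, and
\begin{equation}\label{b3}
\dot w=-k(w-u)-g
\end{equation}
along every particle path. If $\Tm<\infty$, then $\rho$ is unbounded on $[0,\Tm)\times B$.
\end{prop}

\noindent\textbf{Proof.} For radial fields and $\sigma:=\log\rho$, the system becomes
\begin{align}
\partial_t\sigma+\bu\cdot\nabla\sigma&=-\dv\bu\,,\label{b4}\\
\partial_t\bu-\nu\Delta\bu&=(\nu\nabla\sigma-\bu)\cdot\nabla\bu-p'(e^\sigma)\nabla\sigma-\nabla\Phi\,.\label{b5}
\end{align}
There is no vacuum, and local existence follows from the classical scheme of \cite{So80}, which we recall. Let $\bu$ be a radial field with the prescribed initial and boundary values, lying in a fixed large ball of $W_6^{2,1}((0,T)\times B)$. It is bounded in $L^\infty(0,T;W^{5/3,6})$, hence in $L^\infty(0,T;W^{1,\infty})$. The solution $\sigma$ to \eqref{b4} is then bounded in $L^\infty(0,T;W^{1,6})$, and the right-hand side of \eqref{b5} is $O(T^{1/6})$ in $L^6((0,T)\times B)$. By maximal regularity \cite{LSU68}, solving the heat equation with this right-hand side maps the ball into itself for small $T$. The energy estimate for differences, with $\sigma$ measured in $L^\infty(0,T;L^2)$, shows that this map is a contraction in $L^\infty(0,T;L^2)\cap L^2(0,T;H^1)$ and gives uniqueness. The existence time is bounded from below in terms of $\|\sigma(0)\|_{W^{1,6}}+\|\bu(0)\|_{W^{5/3,6}}$. Since $6>5$, the parabolic Sobolev embedding ensures that $\nabla\bu$ is continuous.

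We next apply $\nu\nabla$ to \eqref{b4} and add \eqref{b5}. Since $\nabla\bu$ is symmetric and $\nabla\dv\bu=\Delta\bu$, the field $\bw:=\bu+\nu\nabla\sigma$ solves
\begin{equation}\label{b6}
\partial_t\bw+\bu\cdot\nabla\bw=-k(\bw-\bu)-\nabla\Phi\,.
\end{equation}
This is a linear transport equation for $\bw$ with continuous data and a Lipschitz velocity vanishing on $\partial B$, so it is solved along characteristics. Hence \eqref{b3} holds, $\bw$ is continuous, and $\rho$ is of class $\mathcal C^1$.

Suppose now that $\Tm<\infty$ and that $\rho$ is bounded. Then so are $k$ and $\nabla\Phi$. Equation \eqref{b5} also reads
\begin{equation}\label{b7}
\partial_t\bu+(2\bu-\bw)\cdot\nabla\bu-\nu\Delta\bu=-k(\bw-\bu)-\nabla\Phi\,.
\end{equation}
The maximum principle, applied to each component in \eqref{b6} and \eqref{b7}, gives
$$
\|\bu(t)\|_\infty+\|\bw(t)\|_\infty\le C+C\int_0^t\big(\|\bu\|_\infty+\|\bw\|_\infty\big)\,ds\,.
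$$
Therefore $\bu$, $\bw$, and $\nabla\sigma$ are bounded, and so is $\sigma$ because the mean value of $\rho$ is constant. Maximal regularity for \eqref{b7} then bounds $\bu$ in $W_6^{2,1}((0,\Tm)\times B)$, and thus in $L^\infty(0,\Tm;W^{5/3,6})$. The solution can be continued beyond $\Tm$, a contradiction. \qed

\medskip

We now draw some consequences of \eqref{a8}-\eqref{a9}. Since $0\le Ks^{4/3}-p(s)\le\min\{Ks^{4/3},2\kappa s^{2/3}\}$, the number $c_0:=\int_0^\infty(Ks^{4/3}-p(s))s^{-2}ds$ is finite, and
\begin{equation}\label{b8}
3p(\rho)\le3K\rho^{4/3}\le H(\rho)+c_0\rho\,,\qquad H(\rho)\le3K\rho^{4/3}\,.
\end{equation}
In addition,
\begin{equation}\label{b9}
\inf_{\rho\ge\delta}\rho^{-1/3}p'(\rho)>0\quad\text{ for every }\delta>0\,.
\end{equation}
We also recall the sharp inequality \cite{LY87,BCL09}
\begin{equation}\label{b10}
\frac12\iint\frac{\rho(x)\rho(y)}{|x-y|}\,dx\,dy\le3K\Big(\frac{\|\rho\|_1}{M_c}\Big)^{2/3}\int\rho^{4/3}\,dx\,,
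\end{equation}
which is valid for all non-negative $\rho\in L^1(\RR^3)\cap L^{4/3}(\RR^3)$.

\begin{lem}\label{le4}
Assume \eqref{a8} and \eqref{a10}. Then $dE/dt=-D$. If \eqref{a9} holds as well, then, for $t\in[0,\Tm)$ and $r_0\in(0,R]$,
\begin{equation}\label{b11}
E(t)\ge\frac12\int_B\rho u^2\,dx+3K\Big[1-\Big(\frac{m(t,r_0)}{M_c}\Big)^{2/3}\Big]\int_B\rho^{4/3}\,dx-c_0M-\frac{M^2}{r_0}\,.
\end{equation}
\end{lem}

\noindent\textbf{Proof.} By \eqref{b2} and the identity $\rho H'-H=p$,
\begin{equation}\label{b12}
\frac d{dt}\Big(\int_BH(\rho)\,dx-W\Big)=\int_Bu\,\big(\partial_rp(\rho)+\rho g\big)\,dx\,.
\end{equation}
Adding the scalar product of \eqref{a2} with $\bu$ gives $dE/dt=-D$. Next, the contribution of $\{r>r_0\}$ to $W=\int_B(\rho m/r)\,dx$ is at most $M^2/r_0$. The contribution of $\{r<r_0\}$ is the left-hand side of \eqref{b10} for $\rho\mathbf 1_{\{r<r_0\}}$. Together with \eqref{b8}, this proves \eqref{b11}. \qed

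\medskip

The next result shows that a singularity releases an infinite amount of energy. Its last two steps use tools which are familiar for this viscosity law, namely the Bresch-Desjardins entropy \cite{BD03} and higher moments of the two velocities \cite{MV07,Ha18}.

\begin{prop}\label{pr5}
Assume \eqref{a8}, \eqref{a9}, and \eqref{a10}. If $E$ is bounded from below on $[0,\Tm)$, then $\Tm=\infty$.
\end{prop}

\noindent\textbf{Proof.} Suppose that $\Tm<\infty$. By Lemma~\ref{le4}, $D\in L^1(0,\Tm)$. The constants below do not depend on $t\in[0,\Tm)$.

\emph{Step 1.} By \eqref{b1} and \eqref{b2},
$$
\frac d{dt}\int_B\rho\log\frac Rr\,dx=-\int_B\rho\,\frac ur\,dx\le\Big(\frac{MD}{2\nu}\Big)^{1/2}\,.
$$
Hence $m(t,r_0)\log(R/r_0)\le C$, and we may fix $r_0$ such that $m(t,r_0)\le M_c/2$ for all $t$. Since $E(t)\le E(0)$, it follows from \eqref{b11} that $\int_B\rho u^2dx$ and $\int_B\rho^{4/3}dx$ are bounded. So are $\int_BH(\rho)\,dx$ and $W$, by \eqref{b8} and \eqref{b10}.

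\emph{Step 2.} We multiply \eqref{b3} by $\rho w$ and use \eqref{b12} to obtain
$$
\frac d{dt}\Big(\frac12\int_B\rho w^2dx+\int_BH(\rho)\,dx-W\Big)+\nu\int_B\frac{p'(\rho)}{\rho}|\nabla\rho|^2dx=-\nu\int_Bg\,\partial_r\rho\,dx\,.
$$
An integration by parts shows that the right-hand side is at most $4\pi\nu\int_B\rho^2dx$. Let $h:=(\rho^{2/3}-1)_+$, which is bounded in $L^2(B)$ by Step~1. By \eqref{b9}, the second term on the left is at least $c\|\nabla h\|_2^2$ for some $c>0$. By the Gagliardo-Nirenberg inequality,
$$
4\pi\nu\int_B\rho^2dx\le C\big(1+\|h\|_3^3\big)\le C\big(1+\|h\|_2^{3/2}\|h\|_{H^1}^{3/2}\big)\le c\|\nabla h\|_2^2+C\,.
$$
Thus $\int_B\rho w^2dx$ is bounded. Since $2\nu\,\partial_r\sqrt\rho=\sqrt\rho\,(w-u)$, the radial function $\sqrt\rho$ is bounded in $H^1(B)$, whence $\rho\le C/r$. Therefore
\begin{equation}\label{b13}
g\le C\,,\qquad k+\Big(\frac{p(\rho)}\rho\Big)^2\le\frac C{r^2}\,.
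\end{equation}

\emph{Step 3.} Testing \eqref{a2} with $|\bu|^2\bu$ gives
$$
\frac14\frac d{dt}\int_B\rho u^4dx+\nu\int_B\rho u^2|\nabla\bu|^2dx\le C\int_Bp(\rho)\,u^2|\nabla\bu|\,dx+\int_B\rho g|u|^3dx\,.
$$
By Young's inequality, \eqref{b13}, and \eqref{b1}, the right-hand side is at most
$$
\frac\nu2\int_B\rho u^2|\nabla\bu|^2dx+CD+C\Big(1+\int_B\rho u^4dx\Big)\,.
$$
By Gronwall's lemma, $\int_B\rho u^4dx$ is bounded and $\int_B\rho u^4r^{-2}dx\in L^1(0,\Tm)$. Next, \eqref{b3} and \eqref{b13} give
$$
w^3\dot w\le\frac k4\,u^4+g|w|^3\le C\,\frac{u^4}{r^2}+C(1+w^4)\,,
$$
so that $\int_B\rho w^4dx$ is bounded too. Since $4\nu\,\partial_r\rho^{1/4}=\rho^{1/4}(w-u)$, the function $\rho^{1/4}$ is bounded in $W^{1,4}(B)$, and thus in $L^\infty(B)$. This contradicts Proposition~\ref{pr3}. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Finite time collapse}\label{sec3}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

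We begin with a converse to Proposition~\ref{pr5}. It holds for weak solutions, and $R=\infty$ (that is, $B=\RR^3$) is allowed. Let $T\in(0,\infty]$, $M>0$, and $E_0\in\RR$. We say that $(\rho,\bu,\mathbb T)$ is a \emph{finite energy solution} on $(0,T)$, with mass $M$ and energy at most $E_0$, if $\rho\ge0$ and $\bu$ are radial, $\int_B\rho(t)\,dx=M$ for a.e.\ $t$, and the following properties hold.
\begin{itemize}
\item[(a)] The functions $\rho u^2$, $H(\rho)$, $\rho m/r$, and $|\mathbb T|^2$ are integrable on $(0,t)\times B$ for all $t<T$, and $|\mathbb T|^2\ge2\rho u^2/r^2$.
\item[(b)] Equation \eqref{a2}, with $\sqrt\rho\,\mathbb T$ in place of $\rho\,\mathbb D\bu$, holds when tested with smooth radial vector fields compactly supported in $(0,T)\times B$.
\item[(c)] With $D:=\nu\int_B|\mathbb T|^2dx$, one has $E(t)+\int_0^tD\,ds\le E_0$ for a.e.\ $t\in(0,T)$.
\end{itemize}
The matrix field $\mathbb T$ stands for $\sqrt\rho\,\nabla\bu$, and \eqref{b1} remains valid. The solutions given by Proposition~\ref{pr3} have these properties.

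\begin{thm}\label{th6}
Let $R\in(0,\infty]$. Assume that $p$ satisfies \eqref{a8} and $3p(\rho)\le H(\rho)+c_0\rho$ for some $c_0\ge0$. Consider a finite energy solution on $(0,T)$ with mass $M$ and energy at most $E_0$, and suppose that $y_0:=-E_0-c_0M$ is positive and satisfies $y_0\ge4M^2/R$. Then
\begin{equation}\label{c1}
T\le C_*\Big(\frac{M^4}{\nu y_0^2}+\frac{\nu M}{y_0}\Big)\,,
\end{equation}
where $C_*$ is an absolute constant.
\end{thm}

The assumption on $p$ holds under \eqref{a9}, by \eqref{b8}. It also holds with $c_0=0$ for $p=K\rho^\gamma$, $1<\gamma\le4/3$. Concentrating a fixed profile yields data with arbitrarily negative energy, for $M>M_c$ in the first case and for any mass if $\gamma<4/3$. The strategy of proving a superlinear decay of the energy, with a localization radius adapted to the solution, was introduced for chemotaxis by Winkler \cite{Wi13}.

\medskip

\noindent\textbf{Proof.} Set $y(t):=y_0+\int_0^tD\,ds$, which is finite and non-decreasing on $[0,T)$. By (c),
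\begin{equation}\label{c2}
\int_BH(\rho)\,dx-W+c_0M\le-y(t)\quad\text{ for a.e.\ }t\,.
\end{equation}
Given $\eta\ge y_0$, let
$$
\tau_1:=\frac{M^4}{\nu\eta^2}\,,\qquad\tau_2:=\frac{\nu M}\eta\,,\qquad\tau:=C_1(\tau_1+\tau_2)\,.
$$
We claim that, for a large enough absolute constant $C_1$,
\begin{equation}\label{c3}
y(t_0)\ge\eta\ \text{ and }\ t_0+\tau<T\quad\text{ imply }\quad y(t_0+\tau)\ge2\eta\,.
\end{equation}
Suppose that this fails, so that $\int_{t_0}^{t_0+\tau}D\,dt\le\eta$. Fix a smooth non-increasing function $\chi$ which equals $1$ on $[0,1]$ and $0$ on $[3/2,\infty)$, and put
$$
\lambda:=\frac{2M^2}\eta\le\frac R2\,,\qquad X(x):=\chi\Big(\frac r\lambda\Big)x\,,\qquad V(t):=\int_B\rho\,\bu\cdot X\,dx\,.
$$
By (b), the virial identity
\begin{equation}\label{c4}
\frac{dV}{dt}=\int_B\Big(p(\rho)\dv X-\chi\Big(\frac r\lambda\Big)\frac{\rho m}r\Big)dx+\int_B\big(\rho\,\bu\otimes\bu-\nu\sqrt\rho\,\mathbb T\big):\nabla X\,dx
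\end{equation}
holds in the sense of distributions. Since $\dv X\le3$, it follows from \eqref{c2} that, for a.e.\ $t>t_0$, the first integral is at most
$$
\int_BH(\rho)\,dx+c_0M-W+\frac{M^2}\lambda\le-\frac\eta2\,.
$$
Since $X$ vanishes for $r\ge2\lambda$ and $|\nabla X|\le C$, we infer from \eqref{b1} that
$$
\Big|\int_B\rho\,\bu\otimes\bu:\nabla X\,dx\Big|\le\frac{C\lambda^2}\nu D\,,\qquad\nu\Big|\int_B\sqrt\rho\,\mathbb T:\nabla X\,dx\Big|\le C(\nu MD)^{1/2}\,,
$$
and $|V|\le C\lambda^2(MD/\nu)^{1/2}$, with absolute constants. We test \eqref{c4} with a function $\psi\in\mathcal C_c^\infty(t_0,t_0+\tau)$ such that $0\le\psi\le1$, $\int\psi\,dt\ge\tau/2$, and $|\psi'|\le C/\tau$. As $\int_{t_0}^{t_0+\tau}D^{1/2}dt\le(\eta\tau)^{1/2}$, we obtain
$$
\frac{\eta\tau}4\le C\Big[\frac{\lambda^2\eta}\nu+(\nu M\eta\tau)^{1/2}+\lambda^2\Big(\frac{M\eta}{\nu\tau}\Big)^{1/2}\Big]\,.
$$
After division by $\eta\tau$, this becomes
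$$
1\le C\Big[\frac{\tau_1}\tau+\Big(\frac{\tau_2}\tau\Big)^{1/2}+\frac{\tau_1}\tau\Big(\frac{\tau_2}\tau\Big)^{1/2}\Big]\,,
$$
which is false if $C_1$ is large. This proves \eqref{c3}.

We now apply \eqref{c3} successively with $\eta=2^jy_0$, $j\ge0$. The sum of the corresponding times $\tau$ does not exceed the right-hand side of \eqref{c1} with $C_*:=2C_1$. If $T$ were larger, $y$ would be infinite at some time smaller than $T$, contrary to (a). \qed

\medskip

It remains to show that a supercritical mass drives the energy down to the level required in Theorem~\ref{th6}. From now on $R<\infty$, the assumptions of Theorem~\ref{th1} are in force, and $M>M_c$. We use the scale invariant quantity
$$
z:=r\,\partial_rm=4\pi r^3\rho\,.
$$
Since $\rho>0$, we may take $m\in[0,M]$ as the independent variable at each time. Then $\rho\,dx$ becomes $dm$, and $z$ is a $\mathcal C^1$ function of $m$ with
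\begin{equation}\label{c5}
z|_{m=0}=0\,,\qquad\partial_mz=3+r\,\partial_r\log\rho\,.
\end{equation}
With $\beta:=3(4\pi)^{1/3}/(4K)$, the upper bound in \eqref{a9} reads
\begin{equation}\label{c6}
p'(\rho)\le\frac{z^{1/3}}{\beta r}\,,
\end{equation}
with equality for $p=K\rho^{4/3}$. For this pressure, the hydrostatic equation $\partial_rp(\rho)+\rho g=0$ is therefore equivalent to
\begin{equation}\label{c7}
\partial_mz=3-\beta m\,z^{-1/3}\,,
\end{equation}
a form of the classical homology reduction of the Lane-Emden equation \cite{Ch39}. Our virial functional measures how far the solution is from satisfying \eqref{c7}, in one direction only. For $\theta\in(0,1)$ and $\e>0$ to be chosen later, we define
$$
f(m,s):=3-\frac{\theta\beta m}{(s_++\e)^{1/3}}\,,\quad s\in\RR\,,\qquad b:=\frac{\nu\theta\beta m}{r\,(z+\e)^{1/3}}\,,
$$
and
$$
\mathcal V:=\int_B\rho\,(w+b)_+\,dx\,,\qquad\mathcal J:=\int_0^M\frac{p'(\rho)}r\,\big(\partial_mz-f(m,z)\big)_+\,dm\,.
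$$

\begin{lem}\label{le7}
There is a constant $C_2$, depending only on $\nu$, $K$, $M$, $\theta$, and $\e$, such that
\begin{equation}\label{c8}
\frac{d\mathcal V}{dt}+\mathcal J\le C_2\big(\|z\|_\infty^{1/3}D^{1/2}+D\big)\quad\text{ a.e.\ in }(0,\Tm)\,.
\end{equation}
\end{lem}

\noindent\textbf{Proof.} Set $\Gamma:=w-u+b$. By \eqref{c5},
\begin{equation}\label{c9}
\Gamma=\frac\nu r\big(\partial_mz-f(m,z)\big)\,,\qquad\text{so that}\qquad\mathcal J=\int_B\rho k\,\Gamma_+\,dx\,.
\end{equation}
By \eqref{b2}, $\dot z=z(u/r-\partial_ru)$ and $\dot m=0$. Hence
$$
|\dot b|\le b\Big(\frac43\frac{|u|}r+\frac13|\partial_ru|\Big)\le b\,|\nabla\bu|\,.
$$
Also, $kb\le\theta g$ by \eqref{c6}. It then follows from \eqref{b3} and Young's inequality that
\begin{align*}
\dot w+\dot b&=-k\Gamma+kb-g+\dot b\le-k\Gamma-(1-\theta)g+b\,|\nabla\bu|\\
&\le-k\Gamma+\frac{b^2}{4(1-\theta)g}|\nabla\bu|^2\le-k\Gamma+C|\nabla\bu|^2\,.
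\end{align*}
In the last step we used that the powers of $r$ cancel in $b^2/g$, so that $b^2/g\le\nu^2\beta^2M\e^{-2/3}$.

Where $w+b>0$ we have $\Gamma>-|u|$, and thus $-\Gamma\le-\Gamma_++|u|$. Where $w+b\le0$ we have $\Gamma_+\le|u|$. In both cases the derivative of $(w+b)_+$ along a particle path is, for a.e.\ $t$, at most
$$
-k\Gamma_++k|u|+C|\nabla\bu|^2\,.
$$
We integrate this inequality with respect to $\rho\,dx$ and use \eqref{c9}. Since
$$
\int_B\rho k|u|\,dx\le\frac{\|z\|_\infty^{1/3}}{\nu\beta}\Big(\frac{MD}{2\nu}\Big)^{1/2}
$$
by \eqref{c6} and \eqref{b1}, we arrive at \eqref{c8}. \qed

\medskip

The condition $M>M_c$ enters through the next lemma, in which $\theta$ and $\e$ are fixed.

\begin{lem}\label{le8}
There are $\theta\in(0,1)$ and $\e>0$, depending only on $K$ and $M$, such that the solution to $Z'=f(m,Z)$, $Z(0)=0$, satisfies $Z(M)<0$.
\end{lem}

\noindent\textbf{Proof.} Fix $\bar M\in(M_c,M)$ and put $\theta:=(M_c/\bar M)^{2/3}$. The density $\bar\rho(r):=\vartheta(r/\ell)^3$, $0\le r\le\ell\xi_1$, with $\ell^2:=K/(\pi\theta)$, is in hydrostatic equilibrium for the pressure $(K/\theta)\rho^{4/3}$. By \eqref{a7}, its mass is $\bar M$. As a function of the enclosed mass, $\bar z:=4\pi r^3\bar\rho$ is continuous on $[0,\bar M]$, positive on $(0,\bar M)$, and, by \eqref{c7},
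$$
\bar z'=3-\theta\beta m\,\bar z^{-1/3}\ \text{ in }(0,\bar M)\,,\qquad\bar z(m)\sim3m\ \text{ as }m\to0\,,\qquad\bar z(\bar M)=0\,.
$$
Choose $\eta\in(0,M-\bar M)$ so small that $\theta\beta\bar M(2\eta)^{-1/3}\ge8$. If $\e\le\eta$, then
\begin{equation}\label{c10}
f(m,s)\le-1\quad\text{ for }m\ge\bar M/2\ \text{ and }\ s\le\eta\,.
\end{equation}
Next choose $m_1\in(\bar M/2,\bar M)$ such that $\bar z(m_1)\le\eta/2$, and let $h:=(Z-\bar z)_+$. At the points of $(0,m_1)$ where $h>0$,
$$
h'=\theta\beta m\big(\bar z^{-1/3}-(Z+\e)^{-1/3}\big)\le\beta m\,\bar z^{-4/3}(h+\e)\,.
$$
The function $m\,\bar z^{-4/3}$ is integrable on $(0,m_1)$ and $h(0)=0$. Gronwall's lemma thus gives $h(m_1)\le C\e$, with $C$ independent of $\e$. We fix $\e\le\eta$ such that $C\e\le\eta/2$. Then $Z(m_1)\le\eta$, and \eqref{c10} implies that $Z'\le-1$ on $[m_1,M]$. Hence $Z(M)\le\eta-(M-\bar M)<0$. \qed

\begin{lem}\label{le9}
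Let $\theta$ and $\e$ be given by Lemma~\ref{le8}. There is $c_1>0$, depending only on $p$, $K$, $M$, and $R$, such that
\begin{equation}\label{c11}
\mathcal J\ge c_1\big(1+\|z\|_\infty\big)
\end{equation}
for every positive radial $\mathcal C^1$ density with mass $M$ on a closed ball of radius at most $R$.
\end{lem}

\noindent\textbf{Proof.} On $[0,M]\times\RR$ we have $-A\le f\le3$ with $A:=\beta M\e^{-1/3}$, and $f$ is Lipschitz continuous in its second variable with constant $L:=\beta M\e^{-4/3}$. For $\delta>0$, let $G$ be the set of $m\in[0,M]$ at which $\rho>\delta$. Its complement $G^c$ has measure at most $\delta|B|$. We put
$$
\zeta:=4\pi r^3(\rho-\delta)_+=(z-4\pi\delta r^3)_+\,,\qquad e:=\big(\partial_mz-f(m,z)\big)_+\mathbf 1_G\,.
$$
Then $\zeta$ is a non-negative Lipschitz function of $m$ with $\zeta(0)=0$, and $0\le z-\zeta\le3\delta|B|$. Since $r$ increases with $m$,
\begin{equation}\label{c12}
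\partial_m\zeta\le\mathbf 1_G\,\partial_mz\le f(m,z)\mathbf 1_G+e\quad\text{ a.e.\ in }(0,M)\,.
\end{equation}
Consequently,
$$
\partial_m\zeta\le f(m,\zeta)+3L\delta|B|+A\mathbf 1_{G^c}+e\,.
$$
Gronwall's lemma, applied to $(\zeta-Z)_+$, gives
$$
|Z(M)|\le\zeta(M)-Z(M)\le\exp(LM)\Big((3LM+A)\,\delta|B|+\int_0^Me\,dm\Big)\,.
$$
We fix $\delta$ so small that $\exp(LM)(3LM+A)\,\delta|B|\le|Z(M)|/2$, and conclude that
$$
\int_0^Me\,dm\ge\frac12\exp(-LM)\,|Z(M)|>0\,.
$$
Integrating \eqref{c12} and using $f\le3$, we also have
$$
\|z\|_\infty\le3\delta|B|+3M+\int_0^Me\,dm\,.
$$
The last two inequalities show that $1+\|z\|_\infty\le C\int_0^Me\,dm$. Finally,
$$
\mathcal J\ge\frac1R\,\Big(\inf_{\rho\ge\delta}p'(\rho)\Big)\int_0^Me\,dm\,,
$$
and the infimum is positive by \eqref{b9}. \qed

\medskip

\noindent\textbf{Proof of Theorem~\ref{th1}.} Existence and uniqueness are given by Proposition~\ref{pr3}. If $M\le M_c$, then \eqref{b11} with $r_0=R$ bounds $E$ from below, and $\Tm=\infty$ by Proposition~\ref{pr5}.

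Let $M>M_c$. Since $\|z\|_\infty^{2/3}\le1+\|z\|_\infty$, Lemmas~\ref{le7} and~\ref{le9} and Young's inequality give
$$
\frac{d\mathcal V}{dt}\le-\frac{c_1}2\big(1+\|z\|_\infty\big)+\Lambda D\,,\qquad\Lambda:=C_2+\frac{C_2^2}{2c_1}\,.
$$
By Lemma~\ref{le4}, it follows that
\begin{equation}\label{c13}
\frac d{dt}\big(\mathcal V+\Lambda E\big)\le-\frac{c_1}2\,.
\end{equation}
Set
$$
E_*:=-c_0M-\frac{4M^2}R\,,\qquad t_1:=\frac2{c_1}\Big(\mathcal V(0)+\Lambda\big(E(0)-E_*\big)_+\Big)\,.
$$
If $\Tm>t_1$, then \eqref{c13} and the non-negativity of $\mathcal V$ imply that $E(t_1)\le E_*$. Theorem~\ref{th6} then applies on $(t_1,\Tm)$ with $y_0=4M^2/R$. In any case,
$$
\Tm\le t_1+C_*\Big(\frac{R^2}{16\nu}+\frac{\nu R}{4M}\Big)<\infty\,.
$$
By Proposition~\ref{pr5}, the non-increasing function $E$ is not bounded from below, so that $E(t)\to-\infty$ as $t\to\Tm$. Finally, \eqref{b11} shows that $m(t,r_0)>M_c$ whenever $E(t)<-c_0M-M^2/r_0$. This proves \eqref{a12}. \qed

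\begin{rem}\label{re10}
The wall enters the proof of \eqref{c13} only through the bound on the radius and the identity $dE/dt=-D$. This identity also holds for a star surrounded by vacuum, with a stress-free boundary moving with the fluid. A smooth radial solution to that problem, with positive density up to the boundary and extended by zero, is a finite energy solution in $\RR^3$. By \eqref{c13} and Theorem~\ref{th6} with $R=\infty$, such a solution with $M>M_c$ can be global only if its radius is unbounded and its energy stays above or equal to $-c_0M$.
\end{rem}

\end{document}
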